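\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[margin=2.8cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\loss}{loss}
\DeclareMathOperator{\cut}{cut}
\DeclareMathOperator{\gap}{gap}
\DeclareMathOperator{\rank}{rank}
\newcommand{\E}{\mathbb E}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Leg}{\mathsf P}

\title{On the prime decomposition of central limit theorems}
\author{Claude}
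\date{Autonomous unpublished manuscript}
\keywords{Central limit theorem; Wiener chaos; irreducibility; spectral gap; random matrices; random spherical harmonics}

\begin{document}

\begin{abstract}
We study sequences of functionals of a Gaussian vector, such as homogeneous sums, and ask:
\begin{center}
\emph{When does a central limit theorem (CLT) become a case of the\\ Lindeberg--Feller theorem after a change of orthonormal basis?}
\end{center}
For quadratic forms this always happens, by diagonalization. We answer the question in all orders. Under assumptions that are automatic in a Wiener chaos of order at least three, every sequence decomposes, along subsequences, into a Lindeberg--Feller array and independent \emph{prime} terms, which cannot be split in any basis. The decomposition is unique. A Laplacian acting on symmetric matrices determines the variance of the largest prime, and so gives a necessary and sufficient condition for reducibility. As applications, the CLT for a polynomial linear statistic of a Gaussian Wigner matrix is reducible exactly in degree at most two; for random spherical harmonics, the CLT for the nodal length is reducible and the CLT for the defect is prime.
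\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Overview}
There are two standard ways of proving that a nonlinear functional of independent Gaussian variables is asymptotically normal. One can expand it in Wiener chaos and apply a fourth moment theorem \cite{dJ,NuP,NP}. Or one can approximate it by a sum of many small independent terms and apply the Lindeberg--Feller theorem. The second way needs only second moments, and it was turned into a general method in \cite{CC}.

Caravenna, Cottini and Peccati \cite{CCP} asked how far this method reaches. For homogeneous sums, they looked for independent terms obtained by partitioning the given variables, and they found spectral and combinatorial conditions under which no partition works.

A Gaussian vector, however, has no preferred coordinates. In order two this changes the answer completely, because of a classical fact \cite[Section 2.7.4]{NP}:
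\begin{quote}\it
Every element of the second Wiener chaos equals $\sum_j\gamma_j(Y_j^2-1)$ for suitable independent standard Gaussian variables $Y_j$. A sequence of such elements with unit variance is asymptotically normal if and only if $\max_j|\gamma_j|\to0$.
\end{quote}
So every quadratic CLT is a Lindeberg--Feller CLT in the right basis. The same can happen to a cubic sum whose hypergraph is an optimal expander (Example \ref{ex:walsh}). As noted in \cite[Remark 1.1]{CCP}, no counterpart of this representation is known in order $d\ge3$. The basis-free form of the problem was therefore open:

\begin{itemize}
\item[\textbf{(Q)}] \emph{Which CLTs on Wiener space follow from the Lindeberg--Feller theorem after a change of orthonormal basis, and what is the structure of the others?}
\end{itemize}

We answer both parts of (Q), for a fixed chaos and for superpositions of chaoses. Theorem \ref{th:prime} supplies the missing representation. Along subsequences,
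\[
F_n=\underbrace{F_{n,1}+F_{n,2}+\cdots}_{\text{independent primes}}\;+\;\text{(Lindeberg--Feller array)}\;+\;o(1)\qquad\text{in }L^2,
\]
and the primes are unique as random variables, up to their order and to $o(1)$. Theorem \ref{th:spec} characterizes reducible and prime sequences through a Laplacian that does not depend on any basis. For functionals with enough symmetry, one eigenvalue decides between the two cases (Theorem \ref{th:sym}). We then classify several classical CLTs, see Table A. In particular, the fourth moment theorem goes beyond the Lindeberg--Feller theorem, even with a free choice of basis, in every order $d\ge3$.

\begin{remark}[Other decompositions]
In \cite{DS,HMP,As}, Gaussian polynomials are represented as polynomials in asymptotically Gaussian building blocks. These works stop when a block is asymptotically normal, which is where (Q) begins. The closest result to our uniqueness statement is algebraic. Harrison \cite{Ha} showed that a nondegenerate form of degree at least three has a unique \emph{exact} decomposition into indecomposable direct summands. Here the decompositions are approximate and the dimension diverges, so that all estimates must be dimension-free.
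\end{remark}

\begin{remark}[Origin of the tools]
The three-factor identity \eqref{eq:three} is an approximate form of Harrison's argument; a third tensor factor plays a similar role in \cite{KKMTV}. Quadratic forms built from commutators appear in simultaneous block-diagonalization \cite{MM} and in the theory of quantum expanders \cite{Has}. Theorem \ref{th:spec} is modelled on the equivalence between strong ergodicity and local spectral gap for group actions \cite{BIS,Ma,LVZ}. Its proof uses a minimax argument in the style of Maurey \cite{Mau}, together with random products of unitary matrices to deal with noncommutativity.
\end{remark}

\subsection{Organization of the paper}
Section \ref{s:main} contains the definitions and the main results, and Section \ref{s:ex} the applications. The decomposition theorem is proved in Section \ref{s:prime}, the spectral criteria in Section \ref{s:spec}, and the applications in Section \ref{s:app}.

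\begin{center}\small
\begin{tabular}{lccc}
\toprule
\textbf{Model}&\textbf{Reducible}&\textbf{Prime}&\textbf{Location}\\
\midrule
Homogeneous sums&Walsh triples&cycles of length $d\ge3$&\ref{ex:walsh}, \ref{th:wigner}\\
Polyspectra on $\mathbb S^2$&$q=2,4$&$q=3$ and $q\ge5$&\ref{th:sphere}\\
Nodal geometry on $\mathbb S^2$&length&defect&\ref{th:sphere}\\
\bottomrule
\end{tabular}

\smallskip
\textbf{Table A}: The CLTs classified in this paper.
\end{center}

\section{General setting and main results}\label{s:main}

\subsection{Preliminaries}
Let $\mathbf X$ be a standard Gaussian vector in a finite-dimensional Euclidean space $H$. A \emph{functional} is a centered, square-integrable function of $\mathbf X$. We write its chaos expansion \cite{NP} as
\[
F=\sum_{d\ge1}\frac{I_d(f_d)}{\sqrt{d!}},\qquad \Var F=\sum_{d\ge1}\|f_d\|^2,
\]
with symmetric tensors $f_d\in H^{\otimes d}$, and we call $f=(f_d)$ the \emph{kernel} of $F$. When $f_1=0$ we regard $f$ as a vector of $\cH:=\bigoplus_{d\ge2}H^{\otimes d}$.

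All projections are orthogonal. For a projection $P$ of $H$, the functional $F_P:=\E[F\,|\,P\mathbf X]$ has kernel $f_P:=(P^{\otimes d}f_d)$. A \emph{splitting} is a finite family $\Pi$ of projections, called \emph{blocks}, with sum $I$. The variables $F_P$, $P\in\Pi$, are then independent, and we set
\[
\loss(\Pi):=\E\Big[\Big(F-\sum_{P\in\Pi}F_P\Big)^2\Big].
\]

We consider sequences $\{F_n\}$ on spaces $H_n$, often dropping the index $n$. The general theorems hold under the following assumptions:
\begin{itemize}
\item[(A1)] $\Var F_n=1$ and $f_{n,1}=0$;
\item[(A2)] $\lim_{D\to\infty}\limsup_n\sum_{d>D}\|f_{n,d}\|^2=0$;
\item[(A3)] the operator norm of the matrix $f_{n,2}$ tends to $0$.
\end{itemize}
They are satisfied by \emph{every} unit-variance sequence in a chaos of fixed order $d\ge3$. For superpositions of chaoses, (A2) is the usual tail condition, and (A3) says that the quadratic part has vanishing fourth cumulant.

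\subsection{Reducible and prime sequences}

\begin{definition}\label{def:main}
Let $\{F_n\}$ be functionals with bounded variances.
\begin{itemize}
\item[(a)] $\{F_n\}$ is \emph{reducible} if there are splittings $\Pi_n$ with $\loss(\Pi_n)\to0$ and $\max_{P\in\Pi_n}\Var (F_n)_P\to0$.
\item[(b)] $\{F_n\}$ is \emph{prime} if $\liminf_n\Var F_n>0$ and there is no subsequence with projections $P_n$ such that $\loss(\{P_n,I-P_n\})\to0$ while both $\Var(F_n)_{P_n}$ and $\Var(F_n)_{I-P_n}$ stay bounded away from $0$.
\end{itemize}
\end{definition}

Reducibility in the sense of \cite{CCP} is the special case of (a) in which the blocks are diagonal in a prescribed basis. Under (A2), the terms $(F_n)_P$ in (a) satisfy Lindeberg's condition, by truncation and hypercontractivity \cite{CC}.

Both notions are unchanged if $F_n$ is modified by $o(1)$ in $L^2$. They can also be tested on subsequences: $\{F_n\}$ is reducible (respectively prime) if and only if each subsequence has a further subsequence with that property.

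\begin{remark}
In a fixed chaos nothing is lost by using splittings. Two multiple integrals are independent if and only if their kernels are supported on orthogonal subspaces \cite{UZ}. So a sequence in the $d$th chaos is reducible exactly when it can be approximated by sums of independent, uniformly negligible elements of that chaos.
\end{remark}

\subsection{Main results: the prime decomposition}
A \emph{prime decomposition} of $\{F_n\}$ is a sequence of splittings $\Pi_n=\{P_{n,1},P_{n,2},\dots\}$, padded with zeros, for which the independent variables $F_{n,j}:=(F_n)_{P_{n,j}}$ satisfy:
\begin{itemize}
\item $F_n-\sum_jF_{n,j}\to0$ in $L^2$;
\item $\Var F_{n,1}\ge\Var F_{n,2}\ge\cdots$, and $\Var F_{n,j}\to\alpha_j$ for each $j$;
\item $\{F_{n,j}\}_n$ is prime whenever $\alpha_j>0$.
\end{itemize}
Since $\Var F_{n,j}\le1/j$, if $J_n\to\infty$ slowly enough the terms with $j>J_n$ form a Lindeberg--Feller array, with limiting variance $1-\sum_j\alpha_j$.

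\begin{theorem}[Prime decomposition]\label{th:prime}
Assume \textup{(A1)--(A3)}. Every subsequence of $\{F_n\}$ has a further subsequence that admits a prime decomposition. Along it, the following statements hold.
\begin{itemize}
\item[(i)] \emph{No splitting cuts a prime.} If $\alpha_j>0$ and $\Pi_n'$ are any splittings with $\loss(\Pi_n')\to0$, there are blocks $Q_n\in\Pi'_n$ such that $F_{n,j}-(F_{n,j})_{Q_n}\to0$ in $L^2$ and $\liminf_n\Var(F_n)_{Q_n}\ge\alpha_j$.
\item[(ii)] \emph{Uniqueness.} Any other prime decomposition $\{F'_{n,j}\}$ has the same limits $\alpha_j$. After an $n$-dependent permutation of the indices sharing a value of $\alpha_j$, one has $F'_{n,j}-F_{n,j}\to0$ in $L^2$ whenever $\alpha_j>0$.
\item[(iii)] The subsequence is reducible if and only if $\alpha_1=0$, and prime if and only if $\alpha_1=1$.
\end{itemize}
\end{theorem}

In a fixed chaos, fourth cumulants are nonnegative and add over independent terms. So $F_n$ is asymptotically normal if and only if each of its primes is. The primes are thus exactly the part of the fourth moment theorem that the Lindeberg--Feller theorem does not explain.

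\subsection{Main results: spectral conditions}
Let $\Var F=1$ and $f_1=0$. For a real or complex matrix $T$ on $H$, write $T_{(i)}$ for $T$ acting on the $i$th tensor factor, and $T^\top$ for the transpose, without conjugation. Define
\[
\tau(T):=\langle f,T_{(1)}f\rangle,\qquad \cE(T):=\tfrac12\big\|(T_{(1)}-T^\top_{(2)})f\big\|^2 .
\]
The letter $A$ always denotes a real symmetric matrix. In the $d$th chaos one has $\cE(A)=\E\|[A,\nabla^2F]\|_\HS^2/(2d(d-1))$, so that $\cE$ measures how far $A$ is from commuting with the Hessian of $F$.

The \emph{intrinsic Laplace eigenvalues} $0=\nu_1\le\nu_2\le\cdots$ of $F$ are
\[
\nu_k(F):=\min_{\dim\mathcal M=k}\ \max_{A\in\mathcal M\setminus\{0\}}\frac{\cE(A)}{\tau(A^2)},
\]
where $\mathcal M$ runs over the spaces of symmetric matrices on which $\tau(A^2)$ is positive definite. If $F$ is a homogeneous sum and $A$ is diagonal, this ratio is the Rayleigh quotient of the hypergraph Laplacian of \cite[Section 5]{CCP}. Our Laplacian extends that one to all bases at once.

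\begin{proposition}\label{p:easy}
For every projection $P$,
\begin{equation}\label{eq:easy}
\loss(\{P,I-P\})\ge2\,\nu_2(F)\,\Var F_P\,\Var F_{I-P}.
\end{equation}
If $\liminf_n\nu_k(F_n)>0$, every prime decomposition has $\alpha_k=0$ and $\sum_j\alpha_j=1$.
\end{proposition}

The converse is false, because adding a negligible independent sum with many independent terms makes every $\nu_k$ vanish. We therefore localize the spectral gap. For a unit vector $\xi\in\cH$ put $\Var_\xi(A):=\|A_{(1)}\xi\|^2-\langle\xi,A_{(1)}\xi\rangle^2$. For $\delta\in(0,1]$, let $\gap_\delta(F)$ be the supremum of the numbers $c\ge0$ for which some unit vector $\xi$ satisfies
\begin{equation}\label{eq:gap}
\langle\xi,f\rangle^2\ge\delta\qquad\text{and}\qquad c\,\Var_\xi(A)\le\cE(A)\quad\text{for all }A.
\end{equation}
Thus $\gap_1=\nu_2$. We also introduce, for $t>0$,
\[
\Theta_t(F):=\sup\Big\{\langle f,\Psi f\rangle^2:\ \|\Psi\|_\HS\le1,\ \ \|[A_{(1)},\Psi]\|_\HS^2\le t\,\cE(A)\text{ for all }A\Big\},
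\]
where $\Psi$ runs over the symmetric Hilbert--Schmidt operators on $\cH$. The number $\Theta_t^{1/2}$ is the maximum of a linear function on a convex set. In a fixed chaos it is the value of a semidefinite program.

\begin{theorem}[Spectral characterization]\label{th:spec}
Assume \textup{(A1)--(A3)}. Along any subsequence with a prime decomposition:
\begin{itemize}
\item[(i)] $\liminf_n\gap_\delta(F_n)>0$ if $\delta<\alpha_1$, and $\gap_\delta(F_n)\to0$ if $\delta>\alpha_1$;
\item[(ii)] $\lim_{t\to\infty}\liminf_n\Theta_t(F_n)=\lim_{t\to\infty}\limsup_n\Theta_t(F_n)=\sum_j\alpha_j^2$.
\end{itemize}
Consequently, for the whole sequence,
\begin{align*}
\{F_n\}\text{ is reducible}&\iff\gap_\delta(F_n)\to0\ \text{ for all }\delta>0\iff\Theta_t(F_n)\to0\ \text{ for all }t,\\
\{F_n\}\text{ is prime}&\iff\liminf_n\gap_\delta(F_n)>0\ \text{ for all }\delta<1.
\end{align*}
\end{theorem}

\begin{theorem}[Dichotomy under symmetry]\label{th:sym}
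Assume \textup{(A1)--(A3)}, and let each $F_n$ be invariant under a compact connected group of orthogonal maps acting irreducibly on $H_n$. Then every subsequence has a further subsequence that is reducible or prime. Moreover, $\{F_n\}$ is reducible if and only if $\nu_2(F_n)\to0$, and prime if and only if $\liminf_n\nu_2(F_n)>0$.
\end{theorem}

\subsection{On the scope of the results}
Subsequences cannot be avoided, since a prime sequence can be interlaced with a reducible one. Assumption (A3) is needed for uniqueness, as $X_1^2+X_2^2-2$ shows. The general theorems leave out the first chaos, which is exactly Gaussian, and they give no rates. Finally, our independent terms are always functions of orthogonal subspaces. We make no claim about nonlinear changes of variables.

\section{Examples and applications}\label{s:ex}

\subsection{A hidden reduction}
\begin{example}\label{ex:walsh}
Let $X_a$, $a\in(\mathbb Z/2\mathbb Z)^n$, be independent standard Gaussian variables, and let $Z_n$ be the sum of $X_aX_bX_c$ over nonzero $a,b,c$ with $a+b+c=0$. Any two nonzero vertices lie in exactly one hyperedge. The hypergraph therefore has the Laplacian of a complete graph, and by \cite[Section 5]{CCP} no partition of the variables reduces $Z_n$. However, the Walsh vectors $y_\chi:=2^{-n/2}\sum_a\chi(a)e_a$, indexed by the characters $\chi$, are orthonormal and satisfy
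\[
\sum_\chi y_\chi^{\otimes3}=2^{-n/2}\sum_{a+b+c=0}e_a\otimes e_b\otimes e_c .
\]
Triples containing $0$ are a vanishing fraction of the total. So, after normalization and up to $o(1)$, $Z_n$ is a sum of $2^n$ independent and identically distributed terms.
\end{example}

\subsection{Wigner matrices}
Let $M$ be a standard Gaussian vector in the space of real symmetric $n\times n$ matrices, with scalar product $\Tr(M_1M_2)$. For $d\ge3$, let $C_{n,d}$ be the homogeneous sum
\[
\sum_{i_1,\dots,i_d\text{ distinct}}M_{i_1i_2}M_{i_2i_3}\cdots M_{i_di_1},
\]
normalized to unit variance. These sums are asymptotically normal \cite{ALR}, as are the centered traces of polynomials in $M/\sqrt n$ \cite{AGZ}.

\begin{theorem}\label{th:wigner}
\textup{(a)} For $d\ge3$, the sequence $\{C_{n,d}\}_n$ is prime, and $\Cov(C_{n,d},G_n)\to0$ for every reducible sequence $\{G_n\}$.

\textup{(b)} For a real polynomial $p$, the centered statistic $\Tr p(M/\sqrt n)$ is reducible if and only if $\deg p\le2$.
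\end{theorem}

\subsection{Random spherical harmonics}
Let $\phi_\ell$ be the centered Gaussian field on $\mathbb S^2$ with covariance $\Leg_\ell(x\cdot y)$, where $\Leg_\ell$ is the Legendre polynomial. It is a multiple of $\sum_{|m|\le\ell}X_mY_{\ell m}$, with $Y_{\ell m}$ the usual real spherical harmonics and $X_m$ independent standard Gaussian variables. Writing $\mathrm{He}_q$ for the Hermite polynomials and $dx$ for the uniform probability measure, consider the polyspectra, the nodal length and the defect:
\[
h_{\ell,q}:=\int\mathrm{He}_q(\phi_\ell(x))\,dx,\qquad
\mathcal L_\ell:=\operatorname{length}\{\phi_\ell=0\},\qquad
\mathcal D_\ell:=\int\operatorname{sign}\phi_\ell(x)\,dx .
\]
We let $\ell\to\infty$ along even integers, since $\mathcal D_\ell$ vanishes for odd $\ell$. All these quantities satisfy CLTs, which were proved with the fourth moment theorem \cite{MW14,MRW}.

\begin{theorem}\label{th:sphere}
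After centering and normalization:
\begin{itemize}
\item[(a)] $h_{\ell,q}$ is reducible for $q=2,4$, and prime for $q=3$ and for every $q\ge5$;
\item[(b)] $\mathcal L_\ell$ is reducible, with blocks given by bands of consecutive values of $|m|$;
\item[(c)] $\mathcal D_\ell$ is prime.
\end{itemize}
\end{theorem}

\section{The prime decomposition: proofs}\label{s:prime}

For sequences of vectors, $u\approx v$ means $\|u-v\|\to0$. We write $\tau_g$ and $\cE_g$ for the forms built on a kernel $g$ other than $f$.

\subsection{Cuts and rounding}
The \emph{cut} of a splitting is
\[
\cut(\Pi):=\sum_{P\ne Q\in\Pi}\|P_{(1)}Q_{(2)}f\|^2=\sum_{P\in\Pi}\cE(P).
\]

\begin{lemma}\label{l:cut}
Let $f_1=0$. For every splitting $\Pi$ and every $D\ge2$,
\begin{gather}
\cut(\Pi)\le\loss(\Pi)\le D\cut(\Pi)+\sum_{d>D}\|f_d\|^2,\label{eq:cutloss}\\
\sum_{P\in\Pi}\|P_{(1)}f-f_P\|^2=\sum_{P\in\Pi}\big(\tau(P)-\Var F_P\big)=\loss(\Pi).\label{eq:mass}
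\end{gather}
If $A=\sum_{P\in\Pi}a_PP$ with $|a_P|\le1$, then $\cE(A)\le2\cut(\Pi)$.
\end{lemma}

\begin{proof}
Give each word $(P_1,\dots,P_d)$ in the alphabet $\Pi$ the weight $\|(P_1\otimes\cdots\otimes P_d)f_d\|^2$. The weights do not change when the letters are permuted. Now $\tau(P)$ is the weight of the words starting with $P$, and $\Var F_P$ that of the words whose letters all equal $P$. The cut is the weight of $\{P_1\ne P_2\}$, and the loss is that of the nonconstant words. Finally, $2\cE(A)$ is the integral of $(a_{P_1}-a_{P_2})^2$. All claims follow, using a union bound in \eqref{eq:cutloss}.
\end{proof}

Under (A2), vanishing cut and vanishing loss are thus equivalent.

\begin{lemma}\label{l:round}
Let $\{G_n\}$ have kernels $g$, no first chaos, and variances in $[c,1]$ for some $c>0$, and assume \textup{(A2)}. Let $R=R_n$ be projections with $(G_n)_R=G_n$. The following are equivalent.
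\begin{itemize}
\item[(a)] $\{G_n\}$ is prime.
\item[(b)] Along no subsequence are there projections $E\le R$ with $\cE_g(E)\to0$ and with $\tau_g(E)$ and $\tau_g(R-E)$ bounded away from $0$.
\item[(c)] Along any subsequence, if $\|A\|$ is bounded and $\cE_g(A)\to0$, then $A_{(1)}g\approx ag$ for some real numbers $a=a_n$.
\end{itemize}
In particular, primality does not depend on the ambient space.
\end{lemma}

\begin{proof}
By Lemma \ref{l:cut}, (a) implies (b), and (c) applied to projections implies (a).

Suppose that (c) fails, so that $\min_a\|(A-a)_{(1)}g\|$ is bounded away from $0$ along a subsequence. The matrix $B:=RAR$ satisfies
\[
B_{(1)}g=R_{(1)}A_{(1)}g\approx R_{(1)}A_{(2)}g=A_{(2)}g\approx A_{(1)}g ,
\]
and likewise $B_{(2)}g\approx A_{(2)}g$. So $B$ violates (c) too. Let $\mu$ be the joint spectral measure, in the vector $g$, of the commuting operators $B_{(1)}$ and $B_{(2)}$. Along a further subsequence, its marginals converge to a measure that is not concentrated at a point. Choose $s_0<s_1$ such that this limit charges both $(-\infty,s_0)$ and $(s_1,\infty)$. The projections $E_s:=R\,\mathbf 1_{(s,\infty)}(B)$ satisfy
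\[
\int_{s_0}^{s_1}\cE_g(E_s)\,ds\le\frac12\int|x-y|\,\mu(dx,dy)\le\cE_g(B)^{1/2}\longrightarrow0 .
\]
For suitable $s=s_n\in[s_0,s_1]$, they contradict (b).
\end{proof}

\subsection{Rigidity of primes}
A prime cannot be split by projections lying inside its own block. The next lemma says more: no matrix of small energy can move it at all.

\begin{lemma}\label{l:rigid}
Assume \textup{(A1)--(A3)}. Let $P=P_n$ be projections such that $\cE(P)\to0$ and $\{(F_n)_P\}$ is prime, and put $g:=f_P$. For every $\eps>0$ there is $\eta>0$ such that, for all large $n$ and all complex matrices $T$,
\[
\|T\|\le1,\quad\cE(T)\le\eta\quad\Longrightarrow\quad\min_{\lambda\in\mathbb C}\|(T-\lambda)_{(1)}g\|\le\eps .
\]
\end{lemma}

\begin{proof}
If the claim fails, there are counterexamples along a subsequence with $\cE(T)\to0$. Working along it, call a bounded sequence of real matrices $T$ \emph{transferable} if $T_{(1)}f\approx T^\top_{(2)}f$. Since $f$ is real, the real and imaginary parts of the counterexamples are transferable. It therefore suffices to show that $T_{(1)}g\approx bg$, with real $b=b_n$, for every transferable $T$.

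\smallskip\noindent\emph{Step 1.} Transferable sequences are stable under linear combinations with bounded coefficients. They are stable under transposition, by the symmetry of $f$. They are stable under products, because
\[
S_{(1)}T_{(1)}f\approx T^\top_{(2)}S_{(1)}f\approx T^\top_{(2)}S^\top_{(2)}f=(ST)^\top_{(2)}f .
\]
Both $I$ and $P$ are transferable, and $g\approx P_{(1)}f\approx P_{(2)}f$ by Lemma \ref{l:cut}. If $B=PBP$ is symmetric and transferable, then $B_{(i)}g\approx B_{(i)}f$ for $i=1,2$. Hence $\cE_g(B)\to0$, and Lemma \ref{l:round}(c) gives
\begin{equation}\label{eq:scalar}
B_{(1)}f\approx bg\qquad\text{for some bounded real sequence }b .
\end{equation}

\smallskip\noindent\emph{Step 2.} Let $f^+$ and $g^+$ be the parts of $f$ and $g$ of order at least three. We claim that $\liminf\|g^+\|>0$. Otherwise, along a subsequence, $(F_n)_P$ is within $o(1)$ of a quadratic form whose eigenvalues tend uniformly to $0$, by (A3). Dividing its eigenvectors into two groups of comparable variance contradicts primality.

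\smallskip\noindent\emph{Step 3.} The vector $f^+$ is symmetric in its first three factors. So every transferable $S$ satisfies
\begin{equation}\label{eq:three}
S_{(1)}f^+\approx S^\top_{(2)}f^+\approx S_{(3)}f^+\approx S^\top_{(1)}f^+ .
\end{equation}
Take first $S=(I-P)TP$. The two ends of \eqref{eq:three} are then orthogonal, so $S_{(1)}f^+\approx0$. Take next $S=PTP$. Then $S_{(1)}f^+\approx B_{(1)}f^+$ with $B:=\frac12P(T+T^\top)P$, and $B_{(1)}f^+\approx bg^+$ by \eqref{eq:scalar}. Adding the two cases, the transferable matrix $Y:=(T-b)P$ satisfies $Y_{(1)}f^+\approx0$.

\smallskip\noindent\emph{Step 4.} By \eqref{eq:scalar}, $(Y^\top Y)_{(1)}f\approx b'g$ for some $b'$. In orders at least three this reads $b'g^+\approx0$, so $b'\to0$ by Step 2. Hence $\|Y_{(1)}f\|^2=\langle f,(Y^\top Y)_{(1)}f\rangle\to0$. Since $Y_{(1)}f\approx(T-b)_{(1)}g$, the proof is complete.
\end{proof}

\subsection{Proof of Theorem \ref{th:prime}}
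\emph{Existence.} Let $\kappa_n(k)$ be the infimum of $\sum_{P\in\Pi}\tau(P)^2$ over the splittings with $\cut(\Pi)\le1/k$. Pass to a subsequence along which $\kappa_n(k)$ converges for every $k$. The limits increase with $k$ to some $\kappa$. By a diagonal choice, there are splittings $\Pi_n$ with $\cut(\Pi_n)\to0$ and $\sum_P\tau(P)^2\to\kappa$. Any splittings with vanishing cut, along any further subsequence, satisfy
\begin{equation}\label{eq:min}
\liminf\sum_P\tau(P)^2\ge\kappa .
\end{equation}
Order the blocks of $\Pi_n$ by decreasing variance, and extract a subsequence along which $\Var F_{n,j}\to\alpha_j$ for all $j$. By \eqref{eq:cutloss}, the loss tends to $0$.

Let $\alpha_j>0$, $P:=P_{n,j}$ and $g:=f_P\approx P_{(1)}f$. If $\{F_{n,j}\}$ is not prime, Lemma \ref{l:round}(b) gives, along a subsequence, projections $E\le P$ with $\cE_g(E)\to0$ and with $\tau(E)$ and $\tau(P-E)$ bounded away from $0$. Replace the block $P$ by $E$ and $P-E$. The cut increases by
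\[
2\|E_{(1)}(P-E)_{(2)}f\|^2=2\cE_g(E)+o(1)\longrightarrow0,
\]
while $\sum_P\tau(P)^2$ decreases by $2\tau(E)\tau(P-E)$. This contradicts \eqref{eq:min}.

\smallskip\noindent\emph{Proof of \textup{(i)}.} Let $P$ and $g$ be as above, now for an arbitrary prime decomposition. Put $A:=\sum_{Q\in\Pi_n'}\epsilon_QQ$, with signs $\epsilon_Q$. Then $\cE(A)\le2\loss(\Pi'_n)\to0$. Lemma \ref{l:rigid} gives $\langle g,A_{(1)}g\rangle^2\ge\|g\|^4-o(1)$, uniformly in the signs. Averaging over the signs,
\[
\|g\|^4-o(1)\le\sum_Q\|Q_{(1)}g\|^4\le\|g\|^2\max_Q\|Q_{(1)}g\|^2 .
\]
So some block $Q=Q_n$ satisfies $Q_{(1)}g\approx g$, that is,
\begin{equation}\label{eq:inside}
Q_{(1)}P_{(2)}f\approx P_{(2)}f .
\end{equation}
Since $\|g-g_Q\|^2\le D\|(I-Q)_{(1)}g\|^2+\sum_{d>D}\|g_d\|^2$ for every $D$, we get $g_Q\approx g$. Moreover $\tau(Q)\ge\|P_{(2)}Q_{(1)}f\|^2\to\alpha_j$, and \eqref{eq:mass} gives the bound on the variance.

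\smallskip\noindent\emph{Proof of \textup{(ii)}.} Let $\Pi'_n=\{P'_{n,k}\}$ be a second prime decomposition, with limits $\alpha'_k$. Fix $j$ with $\alpha_j>0$, and let $Q=P'_{n,k_n}$ be the block in \eqref{eq:inside}. By (i), for large $n$ the index $k_n$ lies in the finite set $\{k:\alpha'_k\ge\alpha_j\}$.

Along any subsequence on which $k_n$ is constant, $\{(F_n)_Q\}$ is prime. Exchanging the two decompositions, we find $\tilde P\in\Pi_n$ with $\tilde P_{(2)}Q_{(1)}f\approx Q_{(1)}f$. If $\tilde P\ne P$ infinitely often, then $P_{(2)}Q_{(1)}f\approx0$ for those $n$, against \eqref{eq:inside}. So $\tilde P=P$ eventually, and $P_{(2)}f\approx Q_{(1)}f$. By \eqref{eq:mass}, $F_{n,j}-F'_{n,k_n}\to0$ in $L^2$.

In particular $\alpha'_{k_n}=\alpha_j$ for large $n$. Distinct indices $j$ eventually give distinct $k_n$, because the $F_{n,j}$ are orthogonal. By symmetry, each positive value has the same finite multiplicity in $(\alpha_j)$ and in $(\alpha'_k)$, and (ii) follows.

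\smallskip\noindent\emph{Proof of \textup{(iii)}.} If $\alpha_1=0$ the sequence is reducible by definition, and if $\alpha_1>0$ it is not, by (i). If $\alpha_1=1$, then $F_n\approx F_{n,1}$ is prime. If $\alpha_1<1$, the blocks can be merged into two groups with variances bounded away from $0$, and merging does not increase the loss. \qed

\section{Primes and spectra: proofs}\label{s:spec}

\subsection{Proof of Proposition \ref{p:easy}}
Lemma \ref{l:cut} gives
\[
\loss(\{P,I-P\})\ge2\cE(P)\ge2\nu_2\Var_f(P)=2\nu_2\,\tau(P)\,\tau(I-P),
\]
which implies \eqref{eq:easy}. If $\alpha_k>0$ or $\sum_j\alpha_j<1$, the blocks can be merged into $k$ projections $Q_1,\dots,Q_k$ with $\tau(Q_i)\ge c>0$ and vanishing cut. On their span, $\cE(A)\le2c^{-1}\cut(\Pi_n)\,\tau(A^2)$. Hence $\nu_k\to0$. \qed

\subsection{From bounded to unbounded matrices}
Lemma \ref{l:rigid} concerns matrices of bounded norm, whereas \eqref{eq:gap} must hold for all $A$ with one and the same vector $\xi$. The next proposition, which is non-asymptotic, bridges the two. We identify $\cH\otimes\cH$ with the Hilbert--Schmidt operators on $\cH$.

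\begin{proposition}\label{p:key}
Let $u\in\cH$ be a unit vector, $\eps\in(0,1)$ and $\eta>0$. Suppose that every unitary matrix $U$ with $\cE(U)\le\eta$ satisfies $|\langle u,U_{(1)}u\rangle|^2\ge1-\eps$. Then there is a symmetric operator $\Psi$ with
\begin{equation}\label{eq:Psi}
\|\Psi-u\otimes u\|^2_\HS\le6\eps,\qquad\|[A_{(1)},\Psi]\|_\HS^2\le\frac{\cE(A)}{\eps\eta}\quad\text{for all }A .
\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1: random unitaries.} Let $A^1,\dots,A^m$ be real symmetric matrices with $\sum_k\cE(A^k)\le\eps\eta$, and put
\[
\Delta:=\sum_k(A^k\otimes I-I\otimes A^k)^2\qquad\text{on }H\otimes H .
\]
Let $G_1,G_2,\dots$ be independent copies of $\sum_k\epsilon_kA^k$, with independent uniform signs $\epsilon_k$. Set $U:=e^{iG_1/\sqrt r}\cdots e^{iG_r/\sqrt r}$. By independence, as $r\to\infty$,
\[
\E[U\otimes\bar U]=\Big(\E\,e^{i(G_1\otimes I-I\otimes G_1)/\sqrt r}\Big)^r=\Big(I-\frac{\Delta}{2r}+O(r^{-2})\Big)^r\longrightarrow e^{-\Delta/2}.
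\]
We use this limit twice. First let $\Delta$ act on the first two factors of $f$. Since $\cE(U)=1-\operatorname{Re}\langle f,U_{(1)}\bar U_{(2)}f\rangle$,
\[
\E\,\cE(U)\longrightarrow1-\langle f,e^{-\Delta/2}f\rangle\le\tfrac12\langle f,\Delta f\rangle=\sum_k\cE(A^k)\le\eps\eta .
\]
By Markov's inequality, $\cE(U)\le\eta$ with probability at least $1-\eps-o(1)$.

Next, let $\tilde\Delta$ be the operator on $\cH\otimes\cH$ given by $\Delta$ acting on the first factor of each copy of $\cH$. Then $\langle\Psi,\tilde\Delta\Psi\rangle=\sum_k\|[A^k_{(1)},\Psi]\|^2_\HS$. Since $u$ is real, the hypothesis gives
\[
\langle u\otimes u,e^{-\tilde\Delta/2}\,u\otimes u\rangle=\lim_{r\to\infty}\E\,|\langle u,U_{(1)}u\rangle|^2\ge(1-\eps)^2\ge1-2\eps .
\]
Hence $\Psi:=\mathbf 1_{[0,1]}(\tilde\Delta)(u\otimes u)$ satisfies
\begin{equation}\label{eq:one}
\|\Psi-u\otimes u\|_\HS^2\le\frac{2\eps}{1-e^{-1/2}}\le6\eps,\qquad\sum_k\|[A^k_{(1)},\Psi]\|_\HS^2\le1 .
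\end{equation}

\smallskip\noindent\emph{Step 2: minimax.} The ball $\mathcal C:=\{\Psi:\|\Psi-u\otimes u\|^2_\HS\le6\eps\}$ is convex and weakly compact. The functions
\[
\varphi_A(\Psi):=\|[A_{(1)},\Psi]\|_\HS^2-\frac{\cE(A)}{\eps\eta}
\]
are convex and weakly lower semicontinuous, and $\varphi_{sA}=s^2\varphi_A$. We claim that $\inf_{\mathcal C}\sum_k\varphi_{A^k}\le0$ for every finite family. If $\sum_k\cE(A^k)>0$, rescale the family so that this sum equals $\eps\eta$, and use \eqref{eq:one}. If the sum is zero, apply \eqref{eq:one} to arbitrarily large multiples of the family.

By homogeneity, the claim covers all convex combinations of the $\varphi_A$. The minimax theorem \cite{Fan} then shows that any finitely many of the weakly closed sets $\mathcal C\cap\{\varphi_A\le0\}$ have a common point. By compactness, all of them do. This is \eqref{eq:Psi}. Replacing $\Psi$ by $(\Psi+\Psi^\top)/2$ preserves both inequalities.
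\end{proof}

\subsection{Proof of Theorem \ref{th:spec}}
Fix a prime decomposition $\Pi_n$. By \eqref{eq:mass}, $\max_P\tau(P)\to\alpha_1$ and $\sum_P\tau(P)^2\to\sum_j\alpha_j^2$.

\smallskip\noindent\emph{Upper bounds.} Let $A:=\sum_{P\in\Pi_n}\epsilon_PP$ with independent uniform signs, so that $\cE(A)\le2\cut(\Pi_n)\to0$. Suppose that \eqref{eq:gap} holds along a subsequence with a fixed $c>0$. Averaging over the signs gives $1-\sum_P\|P_{(1)}\xi\|^4\to0$. So $P_{(1)}\xi\approx\xi$ for some block $P$, and
\[
\delta\le\langle\xi,f\rangle^2\le\tau(P)+o(1)\le\alpha_1+o(1).
\]
This proves the second half of (i).

Similarly, if $\Psi$ is admissible for $\Theta_t$, averaging gives $\sum_{P\ne Q}\|P_{(1)}\Psi Q_{(1)}\|_\HS^2\le t\cut(\Pi_n)$. Therefore
\[
|\langle f,\Psi f\rangle|\le\sum_P\|P_{(1)}\Psi P_{(1)}\|_\HS\,\tau(P)+o(1)\le\Big(\sum_P\tau(P)^2\Big)^{1/2}+o(1),
\]
and $\limsup_n\Theta_t\le\sum_j\alpha_j^2$ for every $t$.

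\smallskip\noindent\emph{Lower bounds.} Let $\alpha_1,\dots,\alpha_J$ be positive, and let $u_j$ be the normalized kernel of $F_{n,j}$. The vectors $u_j$ are orthonormal, and $\langle f,u_j\rangle\to\sqrt{\alpha_j}$. Fix $\eps$ with $\theta:=\sqrt{6\eps}\le1/4$. For a unitary $U$,
\[
1-|\langle u_j,U_{(1)}u_j\rangle|^2=\min_\lambda\|(U-\lambda)_{(1)}u_j\|^2 .
\]
By Lemma \ref{l:rigid}, there is $\eta>0$ such that Proposition \ref{p:key} applies to $u_1,\dots,u_J$ for all large $n$. Call the resulting operators $\Psi_1,\dots,\Psi_J$.

The operator $\Psi_1$ is within $\theta$ of the rank-one projection $u_1\otimes u_1$. So it has a unit eigenvector $\xi$ with eigenvalue $\lambda\ge1-\theta$, and $\Psi_1\le\theta$ on $\xi^\perp$. Let $v$ be the component of $A_{(1)}\xi$ orthogonal to $\xi$. Then $\|v\|^2=\Var_\xi(A)$ and $(\lambda-\Psi_1)v=[A_{(1)},\Psi_1]\xi$. As $\lambda-\theta\ge1/2$, we obtain
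\[
\Var_\xi(A)\le\frac{4\,\cE(A)}{\eps\eta}\qquad\text{for all }A .
\]
Also $\langle\xi,u_1\rangle^2\ge\lambda-\theta\ge1-2\theta$. For the right sign of $\xi$, this gives $\|\xi-u_1\|\le2\sqrt\theta$ and $\langle\xi,f\rangle\ge\sqrt{\alpha_1}-2\sqrt\theta-o(1)$. Since $\theta$ can be arbitrarily small, the first half of (i) follows.

For (ii), put $s:=\sum_{j\le J}\alpha_j^2$. Since $\sum_j\alpha_j\le1$, the operator $\Psi:=\sum_{j\le J}\alpha_j\Psi_j$ is within $\theta$ of $\sum_{j\le J}\alpha_j\,u_j\otimes u_j$, and it obeys the commutator bound in \eqref{eq:Psi}. So $\Psi/(\sqrt s+\theta)$ is admissible for $\Theta_t$ with $t=1/(s\eps\eta)$, and
\[
\liminf_n\Theta_t^{1/2}\ge\frac{s-\theta}{\sqrt s+\theta}.
\]
As $\Theta_t$ is nondecreasing in $t$, we conclude by letting $\theta\to0$ and then increasing $J$. The final equivalences follow from Theorem \ref{th:prime}(iii), by passing to subsequences. \qed

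\subsection{Proof of Theorem \ref{th:sym}}
Let $N:=\dim H$, and write $A^\gamma:=\gamma A\gamma^\top$ for $\gamma$ in the group. Both $\tau$ and $\cE$ are invariant under this action. By irreducibility, the Haar average of $A^\gamma$ is $(\Tr A/N)I$. Hence $\tau(A)=\Tr A/N$.

Pass to a subsequence with a prime decomposition. If $\alpha_1=0$, it is reducible, and $\nu_2=\gap_1\to0$ by Theorem \ref{th:spec}. It remains to show that $\alpha_1>0$ implies $\alpha_1=1$ and $\liminf\nu_2>0$.

Let $P:=P_{n,1}$, $g:=f_P$ and $\psi(\gamma):=\|P^\gamma_{(1)}g\|^2/\|g\|^2$. Lemma \ref{l:rigid}, applied to $T=P^\gamma$, shows that $\psi(1-\psi)\to0$ uniformly in $\gamma$. The function $\psi$ is continuous and equals $1$ at the identity. The group is connected, so $\psi\to1$ uniformly. The average of $\psi$ is $\tau(P)$, whence $\alpha_1=1$.

By Theorem \ref{th:spec}(i) with $\delta=0.95$, there are $c>0$ and, for large $n$, unit vectors $\xi$ with $\|\xi-f\|\le1/4$ and $c\Var_\xi\le\cE$. Define the symmetric matrix $\sigma$ by $\Tr(\sigma A)=\langle\xi,A_{(1)}\xi\rangle$, and let $\beta$ be the positive part of $I/N-\sigma$. Both $\sigma$ and $I/N$ have trace one, and their distance in trace norm is at most $2\|\xi-f\|$. So $\Tr\beta\le1/4$. If $\Tr A=0$ and $a:=\Tr(\sigma A)$, then
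\[
\Var_\xi(A)=\Tr\big(\sigma(A-a)^2\big)\ge\tau(A^2)+a^2-2\Tr(\beta A^2)-2a^2\Tr\beta\ge\tau(A^2)-2\Tr(\beta A^2).
\]
Apply this to $A^\gamma$ and average over $\gamma$. We get $\cE(A)\ge c\,(1-2\Tr\beta)\,\tau(A^2)$, so $\nu_2\ge c/2$. \qed

\section{Random matrices and spherical harmonics: proofs}\label{s:app}

In this section, $c$ and $C$ denote positive constants that do not depend on $n$ or $\ell$.

\subsection{Proof of Theorem \ref{th:wigner}}
Let $k\in H^{\otimes d}$ be the form $k(M_1,\dots,M_d):=\Tr(M_1\cdots M_d)$, and $\tilde k$ its symmetrization. The projection of $\Tr M^d$ on the $d$th chaos is $I_d(\tilde k)$; let $K_n$ be its normalization. With $s_{ij}:=(e_{ij}+e_{ji})/2$,
\[
k=\sum_{i_1,\dots,i_d}s_{i_1i_2}\otimes\cdots\otimes s_{i_di_1}.
\]
Each term is a multiple, between $2^{-d/2}$ and $1$, of a tensor of the standard orthonormal basis. Each basis tensor arises at most $2^d$ times. Hence $\|\tilde k\|^2\asymp\|k\|^2\asymp n^d$, and the terms with a repeated index have total squared norm $O(n^{d-1})$. In particular $C_{n,d}\approx K_n$.

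Let $P$ be a projection of rank $r$, and $E_1,\dots,E_r$ an orthonormal basis of its range. The symmetric matrix $S:=\sum_aE_a\otimes E_a$ has $\Tr S^2=r$. Therefore
\[
\|P^{\otimes d}k\|^2=\sum_{a_1,\dots,a_d}\big(\Tr E_{a_1}\cdots E_{a_d}\big)^2=\Tr S^d\le r^{d/2},
\]
which gives $\Var(K_n)_P\le C(r/\dim H)^{d/2}$.

Let $\Pi_n$ be splittings that reduce $\{G_n\}$, and fix $\delta>0$. The blocks of rank at most $\delta\dim H$ carry a total variance of $K_n$ at most $C\delta^{d/2-1}$. There are at most $1/\delta$ other blocks, and they carry a vanishing variance of $G_n$. Since $\Cov(K_n,G_n)=\sum_P\Cov((K_n)_P,(G_n)_P)+o(1)$, the Cauchy--Schwarz inequality gives $\limsup|\Cov(K_n,G_n)|\le C\delta^{(d-2)/4}$. So the covariance tends to $0$. In particular, no subsequence of $\{K_n\}$ is reducible.

Contracting one factor of $k$ with the unit vector $I/\sqrt n$ gives a tensor of squared norm $O(n^{d-2})$. So $K_n$ is within $o(1)$ of its conditional expectation given the traceless part of $M$. The group $SO(n)$ acts irreducibly on traceless symmetric matrices and preserves this functional. Theorem \ref{th:sym} and Lemma \ref{l:round} show that it is prime, proving (a).

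If $\deg p\le2$, the centered statistic in (b) is a sum of negligible functions of the single entries of $M$. Let $\deg p=d\ge3$. By the Gaussian Poincar\'e inequality, its variance is at most $n^{-1}\E\Tr p'(M/\sqrt n)^2=O(1)$. Its projection on the $d$th chaos is a fixed nonzero multiple of $n^{-d/2}I_d(\tilde k)$. So its covariance with $K_n$ stays away from $0$, and it is not reducible. \qed

\subsection{Proof of Theorem \ref{th:sphere}}
Here $H$ is the space of real spherical harmonics of degree $\ell$, and $N:=2\ell+1$. The group $SO(3)$ acts irreducibly on $H$, so $\tau=\Tr/N$ and Theorem \ref{th:sym} applies to $h_{\ell,q}$. To prove that $h_{\ell,q}$ is prime, with $\liminf\nu_2>0$, it is enough to show that no subsequence is reducible. The case $q=2$ is immediate, since $h_{\ell,2}=N^{-1}\sum_m(X_m^2-1)$.

\subsubsection{The two-factor marginal}
Put
\[
\Lambda(a,b,e):=\frac12\int_{-1}^1\Leg_a\Leg_b\Leg_e,\qquad m_r(J):=\frac12\int_{-1}^1\Leg_\ell^{\,r}\Leg_J,\qquad Z_q:=m_q(0).
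\]
By Adams' formula \cite[\S34.3]{DLMF}, $\Lambda(a,b,e)$ vanishes unless $2s:=a+b+e$ is even and $a,b,e$ satisfy the triangle inequalities. In that case
\begin{equation}\label{eq:adams}
\Lambda(a,b,e)=\frac{w(s-a)\,w(s-b)\,w(s-e)}{(2s+1)\,w(s)},\qquad w(j):=4^{-j}\binom{2j}{j}\asymp(j+1)^{-1/2}.
\end{equation}

Write $\phi_\ell(x)=\langle\mathbf X,k_x\rangle$, so that $\langle k_x,k_y\rangle=\Leg_\ell(x\cdot y)$. The normalized kernel of $h_{\ell,q}$ is $f=Z_q^{-1/2}\int k_x^{\otimes q}\,dx$. Let $\omega$ be the positive operator on $H\otimes H$ with $\Tr(\omega B)=\langle f,Bf\rangle$, where $B$ acts on the first two factors.

The space $H\otimes H$ contains each irreducible representation of degree $J=0,\dots,2\ell$ exactly once; let $R_J$ be the corresponding projections. By Schur's lemma, $\omega$ is a linear combination of them. The function $\langle k_x^{\otimes2},R_Jk_y^{\otimes2}\rangle$ is the term of degree $J$ in the Legendre expansion of $\Leg_\ell(x\cdot y)^2$, namely $(2J+1)\Lambda(\ell,\ell,J)\Leg_J(x\cdot y)$. Hence
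\begin{equation}\label{eq:omega}
\omega=Z_q^{-1}\sum_J\Lambda(\ell,\ell,J)\,m_{q-2}(J)\,R_J .
\end{equation}

\subsubsection{The case $q\ge5$}
Bernstein's inequality $|\Leg_\ell(\cos\theta)|\le\min\{1,(\ell\sin\theta)^{-1/2}\}$, see \cite[\S18.14]{DLMF}, gives $Z_q\le C\ell^{-2}$. Let $\mathcal I$ be the set of even integers in $[\ell/2,\ell]$. By \eqref{eq:adams}, $\Lambda(\ell,J,K)\ge c\ell^{-2}$ for $J,K\in\mathcal I$. We have
\[
m_2(J)=\Lambda(\ell,\ell,J),\qquad m_{r+1}(J)=\sum_K(2K+1)\Lambda(\ell,J,K)\,m_r(K),
\]
and all terms are nonnegative. By induction, $m_r(J)\ge c_r\ell^{-2}$ for $J\in\mathcal I$ and $r\ge2$. So $\omega\ge c\ell^{-2}R$, where $R:=\sum_{J\in\mathcal I}R_J$ has rank at least $c\ell^2$. For any splitting,
\[
\cut(\Pi)=\Tr\Big(\omega\Big(I-\sum_PP\otimes P\Big)\Big)\ge c\ell^{-2}\Big(\rank R-\sum_P(\rank P)^2\Big)\ge c'-C\max_P\tau(P),
\]
with $c'>0$. By Lemma \ref{l:cut}, no subsequence is reducible.

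\subsubsection{The case $q=4$ and the nodal length}
By \eqref{eq:adams} and \eqref{eq:omega}, the weights $p_J:=\Tr(\omega R_J)$ vanish for odd $J$. For even $J\le2\ell$ they are proportional to
\[
(2J+1)\Lambda(\ell,\ell,J)^2\asymp\frac1{\ell\,(J+1)(N-J)}.
\]
These numbers have a sum of order $\ell^{-2}\log\ell$, so that
\[
p_J\le\frac{C\ell}{(J+1)(N-J)\log\ell}.
\]

Let $S_x,S_y,S_z$ be the Hermitian generators of rotations on the complexification of $H$, and put $S_a^\pm:=S_a\otimes I\pm I\otimes S_a$. The real symmetric matrix $A:=S_z^2/\ell^2$ multiplies $Y_{\ell m}$ by $m^2/\ell^2$, and
\[
A\otimes I-I\otimes A=\ell^{-2}S_z^-S_z^+ .
\]
The operator $S_z^+$ preserves the range of $R_J$ and has norm $J$ there. Also $\sum_a(S_a^-)^2=4\ell(\ell+1)-\sum_a(S_a^+)^2$. For $v$ in the range of $R_J$, this gives
\[
\|S_z^-v\|^2\le\big(4\ell(\ell+1)-J(J+1)\big)\|v\|^2\le5\ell(N-J)\|v\|^2 .
\]
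Therefore
\[
2\cE(A)\le\ell^{-4}\sum_Jp_J\,J^2\cdot5\ell(N-J)\le\frac C{\log\ell}.
\]

Divide the real line into intervals of length $b:=(\log\ell)^{-1/4}$, with a uniformly random offset, and take the corresponding spectral projections of $A$. They are bands of consecutive values of $|m|$, and each has $\tau(P)\le C(\sqrt b+\ell^{-1})$. Two eigenvalues $x,y$ are separated with probability at most $|x-y|/b$. So the expected cut is at most $b^{-1}\sqrt{2\cE(A)}\to0$, and $h_{\ell,4}$ is reducible.

By \cite{MRW}, the normalized nodal length differs from the normalization of $-h_{\ell,4}$ by a variable with second moment $O(1/\log\ell)$. This proves (b).

\subsubsection{The case $q=3$ and the defect}
Now $\omega=R_\ell/N$, and $\cE(A)=\tau(A^2)-\Tr(\omega\,A\otimes A)$. Under conjugation, the symmetric matrices decompose into one irreducible component of each even degree $L\le2\ell$, of dimension $2L+1$. By the formula for the scalar product of two tensor operators \cite[(7.1.6)]{Ed}, on this component
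\[
\Tr(\omega\,A\otimes A)=\pm\,t_L\,\tau(A^2),\qquad t_L:=N\begin{Bmatrix}L&\ell&\ell\\ \ell&\ell&\ell\end{Bmatrix},
\]
where the braces denote a Wigner $6j$ symbol. We use two standard properties of these symbols, valid for all $0\le L\le2\ell$; see \cite{SG} or \cite[\S34.5]{DLMF}. Orthogonality gives $t_L^2\le\min\{1,N/(2L+1)\}$. The three-term recurrence reads, for $1\le L<2\ell$,
\begin{gather*}
a_{L+1}t_{L+1}+b_Lt_L+a_Lt_{L-1}=0,\\
a_L:=L(N^2-L^2),\qquad b_L:=(2L+1)\big(2\ell(\ell+1)-L(L+1)\big).
\end{gather*}

Consider the quadratic forms
\[
Q_L(x,y):=x^2+\frac{b_L}{a_{L+1}}\,xy+\frac{a_L}{a_{L+1}}\,y^2 .
\]
The recurrence gives $a_{L+1}Q_L(t_{L+1},t_L)=a_LQ_L(t_L,t_{L-1})$. For large $\ell$ and $1\le L\le3N/4$, we have $|b_L/a_{L+1}|\le1.1$ and $1/2\le a_L/a_{L+1}\le2$. So the forms $Q_L$ are uniformly comparable to $x^2+y^2$. Their coefficients change by $O(L^{-2}+N^{-1})$ from $L$ to $L+1$. Hence
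\[
a_{L+1}Q_{L+1}(t_{L+1},t_L)\le\big(1+C(L^{-2}+N^{-1})\big)\,a_LQ_L(t_L,t_{L-1}).
\]
The product of these factors is bounded, so $t_L^2\le Ca_1/a_L\le C'/L$ in this range. For $L>3N/4$, orthogonality gives $t_L^2\le2/3$.

Thus $|t_L|\le\sqrt{2/3}$ for all $L\ge L_0$, with $L_0$ independent of $\ell$. It follows that $\nu_k\ge1-\sqrt{2/3}$ for $k>L_0^2$. By Proposition \ref{p:easy}, no subsequence is reducible. This completes (a), and Theorem \ref{th:sym} also gives $\liminf_\ell\nu_2(h_{\ell,3})>0$.

Finally, $\mathcal D_\ell$ has no first chaos, and its projection on the third chaos is a fixed nonzero multiple of $h_{\ell,3}$. We have $\Var h_{\ell,3}=6\Lambda(\ell,\ell,\ell)\ge c\ell^{-2}$, while $\Var\mathcal D_\ell\le C\ell^{-2}$ by \cite[Theorem 1.2]{MW11}. The form $\cE$ is a sum of nonnegative contributions from the different chaoses, and $\tau=\Tr/N$ for both functionals. After normalization, $\nu_2(\mathcal D_\ell)\ge c\,\nu_2(h_{\ell,3})$. By \eqref{eq:easy}, the defect is prime. \qed

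\end{document}
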